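\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bZ}{\mathbb{Z}}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Rapid decay and $C^*$-simplicity]{Rapid decay, growth of subgroups and $C^*$-simplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

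\begin{abstract}
Let $\G$ be a countable discrete group with the rapid decay property. We show
that $\G$ is $C^*$-simple if and only if its amenable radical is trivial. This
follows from a result that holds in every countable group: the closure of the
conjugacy class of a subgroup of subexponential growth carries an invariant
random subgroup. We also show that stationary states and stationary random
subgroups of subexponential growth are invariant.
\end{abstract}
\maketitle

\section{Introduction}

Let $\G$ be a countable discrete group. One says that $\G$ is
\emph{$C^*$-simple} when $C_r^*(\G)$ is a simple algebra, and that $\G$ has the
\emph{unique trace property} (UTP) when $C_r^*(\G)$ has exactly one tracial
state. Both properties can be read off from the conjugation action of $\G$ on
the compact space $\Sub(\G)$ of its subgroups. The invariant probability
measures of this action are the \emph{invariant random subgroups} (IRSs)
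\cite{AGV}, and its minimal subsystems are the \emph{uniformly recurrent
subgroups} (URSs) \cite{GW}. The UTP is equivalent to triviality of the
amenable radical $\Rad(\G)$, and to the absence of non-trivial amenable IRSs
\cite{BDL,BKKO}. By Kennedy's theorem \cite{Kennedy}, $C^*$-simplicity is
equivalent to the absence of non-trivial amenable URSs.

The inheritance of these properties by IRSs and URSs is now understood. Amrutam
and Kalantar \cite{AK} proved that $C^*$-simplicity passes to almost every
member of an IRS, and Bray and Kennedy \cite{BK} proved that it passes to the
generic member of a URS (see also \cite{HK26}).

This paper concerns the gap between the two properties. Every $C^*$-simple group
has the UTP, but Le Boudec \cite{LB} showed that the converse fails. By the
results above, a counterexample must have an amenable URS that carries no IRS.
This cannot happen in linear groups, or in groups with only countably many
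amenable subgroups \cite{BKKO}.

It is natural to ask whether it can happen in a group with rapid decay. Fix a
length function $|\cdot|$ on $\G$, write $B_R=\{g:|g|\le R\}$, and put
\[
D(R)=\sup\big\{\|\lambda(f)\| : f\in\bC\G,\ \supp f\subseteq B_R,\ \|f\|_2=1\big\},
\]
where $\lambda$ is the left regular representation. The group has \emph{rapid
decay} if $D$ is bounded by a polynomial \cite{Haagerup,Jolissaint}, and
\emph{subexponential decay} if $\log D(R)=o(R)$ (cf.\ \cite{KPT}). We refer to
\cite{Chatterji} for the many groups known to have rapid decay. The closest
earlier work is that of Alam, Gondek, Kalantar and Pham \cite{AGKP}, who derive
topological freeness from growth conditions. As far as we know, the question
itself has remained open. We answer it.

\begin{thmx}\label{thm:A}
Let $\G$ be a countable group that has rapid decay, or just subexponential
decay, with respect to some length function. Then $\G/\Rad(\G)$ is
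$C^*$-simple. In particular, $\G$ is $C^*$-simple if and only if $\Rad(\G)$ is
trivial.
\end{thmx}

Decay enters the proof only through the growth of amenable subgroups. We say
that a subgroup $H\le\G$ has \emph{subexponential growth in $\G$} if
\[
\liminf_{n\to\infty}\frac1n\log|H\cap S^n|=0
\]
for every finite symmetric set $S\subseteq\G$ containing $e$. The next theorem
makes no assumption on the ambient group.

\begin{thmx}\label{thm:B}
Let $\G$ be a countable group.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $H$ has subexponential growth in $\G$, then the closure of its
conjugacy class carries an IRS and contains a subgroup of $\Rad(\G)$.
\item If the stabilizer of some point of the Furstenberg boundary has
subexponential growth in $\G$, then it equals $\Rad(\G)$, and $\G/\Rad(\G)$ is
$C^*$-simple.
\end{enumerate}
\end{thmx}

Recall that $H$ is \emph{confined} if the trivial subgroup is not a limit of
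conjugates of $H$. By (i), \emph{in a finitely generated group with trivial
amenable radical, every confined subgroup grows exponentially in the word
metric}. Lower bounds on the growth of confined subgroups and of stationary
random subgroups were known in the presence of negative curvature
\cite{CGYZ,GL}. Since growth in a finitely generated group is at most
exponential, Le Boudec's finitely generated examples show that the growth type
in Theorem~\ref{thm:B} cannot be improved.

Our proof also establishes a rigidity statement for random walks. Call a
probability measure $\mu$ on $\G$ \emph{admissible} for a length function if its
support generates $\G$ and $\sum_s\mu(s)|s|<\infty$. Call a positive definite
function $\varphi$ \emph{subexponential} if
\[
\log\sum_{g\in B_R}|\varphi(g)|^2=o(R).
\]

\begin{thmx}\label{thm:C}
Let $\G$ be a countable group with a length function, and let $\mu$ be
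admissible.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every subexponential $\mu$-stationary state on $C^*(\G)$ is a trace.
\item Every $\mu$-stationary probability measure on the states of $C^*(\G)$ that
is concentrated on subexponential states is $\G$-invariant. In particular, a
$\mu$-stationary random subgroup $H$ with $\log|H\cap B_R|=o(R)$ almost surely
is an IRS.
\end{enumerate}
\end{thmx}

Boutonnet and Houdayer \cite{BH} proved that stationary states are traces for
higher rank lattices and specially chosen measures $\mu$. Hartman and Kalantar
\cite{HK} proved that $\G$ is $C^*$-simple exactly when, for \emph{some} $\mu$,
the canonical trace is the only $\mu$-stationary state on $C_r^*(\G)$; see
\cite{CGS} for related work on amenable stationary random subgroups. Under
subexponential decay, \emph{every} admissible $\mu$ can be used. For these
groups we also extend the theorem of \cite{AK} from invariant to stationary
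random subgroups.

\begin{corx}\label{cor:D}
Let $\G$ have subexponential decay with respect to a length function, and let
$\mu$ be admissible for it.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every $\mu$-stationary state on $C_r^*(\G)$ is a trace, and for every
$g\notin\Rad(\G)$,
\[
\lim_{n\to\infty}\Big\|\frac1n\sum_{k=0}^{n-1}\sum_{s\in\G}
\mu^{*k}(s)\lambda(s^{-1}gs)\Big\|=0 .
\]
\item If $\Rad(\G)$ is trivial, then almost every member of every
$\mu$-stationary random subgroup is $C^*$-simple.
\end{enumerate}
\end{corx}

The hypotheses of these results are sufficient but not necessary. For instance,
$\mathrm{SL}_3(\bZ)$ is $C^*$-simple and has amenable subgroups of exponential
growth.

Everything follows from one inequality, Proposition~\ref{prop:main}. We insert
a small perturbation of mean zero before each step of the random walk. The
perturbed product is a martingale up to translations, so its $\ell^2$-norm grows
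slowly, and its support lies in a ball of linear radius. A state of slow growth
therefore takes small values on it, and complex analysis turns this into a bound
on the first-order term. This last step is modelled on the use of interpolation
in the multivariate Golden--Thompson inequality of Sutter, Berta and Tomamichel
\cite{SBT}. The estimate as a whole is in the spirit of the matrix Azuma
inequality \cite{Tropp}, with the growth of the state in place of the dimension.

\section{Preliminaries}\label{sec:prelim}

We fix notation and collect the known results that we use. In what follows $\G$
always denotes a countable discrete group.

\subsection{Random subgroups}
The space $\Sub(\G)$ has the topology of pointwise convergence of indicator
functions. It is compact and metrizable, and the amenable subgroups form a
closed invariant subset. We use the following theorem of Bader, Duchesne and
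L\'ecureux.

\begin{theorem}[{\cite[Theorem~1.4]{BDL}}]\label{thm:BDL}
An IRS of $\G$ that is concentrated on amenable subgroups is concentrated on
subgroups of $\Rad(\G)$.
\end{theorem}

\begin{lemma}\label{lem:rad}
The map $H\mapsto\Rad(H)$ from $\Sub(\G)$ to itself is Borel and
$\G$-equivariant.
\end{lemma}

\begin{proof}
Equivariance is clear. An element $g$ lies in $\Rad(H)$ if and only if $g\in H$
and $H$ contains no finite set $E$ for which $\langle hgh^{-1}:h\in E\rangle$ is
non-amenable. For fixed $g$, this is a closed condition on $H$.
\end{proof}

\subsection{Positive definite functions}
Let $\cP(\G)$ be the set of positive definite functions $\varphi$ on $\G$ with
$\varphi(e)=1$, with the topology of pointwise convergence. We identify it with
the state space of the full group $C^*$-algebra $C^*(\G)$. The group acts on it
by
\[
(g\varphi)(x)=\varphi(g^{-1}xg),
\]
and the fixed points are the traces. The map $H\mapsto 1_H$ embeds $\Sub(\G)$
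equivariantly as a closed subset of $\cP(\G)$.

For a probability measure $\mu$ on $\G$, we write
$\mu*\varphi=\sum_s\mu(s)\,s\varphi$. We define $\mu*\eta$ in the same way for a
Borel probability measure $\eta$ on $\cP(\G)$. A state or a measure is
\emph{$\mu$-stationary} if it is fixed by this operation. A
\emph{$\mu$-stationary random subgroup} is a $\mu$-stationary measure on
$\Sub(\G)$.

For $E\subseteq\G$, put
\[
\|\varphi\|_E=\Big(\sum_{g\in E}|\varphi(g)|^2\Big)^{1/2}.
\]
Thus $\|1_H\|_E^2=|H\cap E|$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
|\varphi(f)|\le\|\varphi\|_E\,\|f\|_2
\qquad(f\in\bC\G,\ \supp f\subseteq E).
\end{equation}

By a \emph{monomial} on $\cP(\G)$ we mean a function
$\psi\mapsto\psi(x_1)\cdots\psi(x_m)$ with $m\ge1$ and $x_1,\dots,x_m\in\G$.
Since $\psi(e)=1$ and $\overline{\psi(x)}=\psi(x^{-1})$, the monomials span a
unital $*$-algebra that separates points. Hence a measure on $\cP(\G)$ is
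determined by its values on monomials.

\subsection{The Furstenberg URS}
A \emph{$\G$-boundary} is a minimal and strongly proximal compact $\G$-space,
and the Furstenberg boundary $\partial_F\G$ is the universal one. The stabilizers
of its points are amenable and contain $\Rad(\G)$ \cite{BKKO}. They form a URS
\[
\cA_\G=\{\G_x:x\in\partial_F\G\},
\]
called the \emph{Furstenberg URS} \cite{LBMB}. A group that acts freely on some
boundary is $C^*$-simple \cite{KK}. Every trace on $C_r^*(\G)$ vanishes on
$\lambda(g)$ for $g\notin\Rad(\G)$ \cite[Theorem~4.1]{BKKO}. Finally, a
$C^*$-simple group has trivial amenable radical.

\subsection{Decay}
A \emph{length function} is a map $|\cdot|:\G\to[0,\infty)$ with $|e|=0$,
$|g^{-1}|=|g|$ and $|gh|\le|g|+|h|$. Subexponential decay passes to subgroups,
with the restricted length function. The next lemma is standard; for subgroups
it goes back to Jolissaint \cite{Jolissaint}.

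\begin{lemma}\label{lem:decay}
Every state $\varphi$ on $C_r^*(\G)$ satisfies $\|\varphi\|_{B_R}\le D(R)$, and
every amenable subgroup $H$ satisfies $|H\cap B_R|\le D(R)^2$. Consequently, if
$\G$ has subexponential decay, then every state on $C_r^*(\G)$ is
subexponential, and every amenable subgroup has subexponential growth in $\G$.
\end{lemma}

\begin{proof}
For a finite set $E\subseteq B_R$, let $f=\overline{\varphi}\,1_E$. Then
\[
\|\varphi\|_E^2=\varphi(f)\le\|\lambda(f)\|\le D(R)\|\varphi\|_E ,
\]
which proves the first bound. If $H$ is amenable, then the representation
$\ell^2(\G/H)$ is weakly contained in $\lambda$. So its coefficient $1_H$ is a
state on $C_r^*(\G)$, and the second bound follows from the first. For the last
assertion, note that $S^n\subseteq B_{cn}$ with $c=\max_{s\in S}|s|$.
\end{proof}

\section{Proof of the main results}

We start with a lemma from complex analysis, which is a weak form of Carleman's
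formula.

\begin{lemma}\label{lem:carleman}
Let $G$ be an entire function with $G(0)=1$ and $|G(iy)|\le1$ for all real $y$.
Then, for every $r>0$,
\[
\re G'(0)\le\frac{2}{\pi r}\int_{-\pi/2}^{\pi/2}
\log^+|G(re^{i\theta})|\,\cos\theta\,d\theta .
\]
\end{lemma}

\begin{proof}
The function $u=\log^+|G|$ is continuous and subharmonic, and it vanishes on the
imaginary axis. Let $v$ be the solution of the Dirichlet problem on the disc
$|z|\le r$ with boundary values $u(z)$ for $\re z\ge0$ and $-u(-\bar z)$ for
$\re z\le0$. These boundary values are continuous because $u(\pm ir)=0$.

By uniqueness, $v(-\bar z)=-v(z)$, so $v$ vanishes on the imaginary diameter.
Thus $u=v$ on the boundary of the right half-disc, and the maximum principle
gives $u\le v$ inside it. In particular, $\log|G(x)|\le v(x)$ for $0<x<r$. Both
sides vanish at $x=0$. Dividing by $x$ and letting $x\to0$, we get
\[
\re G'(0)\le\frac{\partial v}{\partial x}(0)
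=\frac1{\pi r}\int_{-\pi}^{\pi}v(re^{i\theta})\cos\theta\,d\theta .
\]
The integrand is unchanged under $\theta\mapsto\pi-\theta$, so the two halves of
the circle contribute equally.
\end{proof}

We now set up the main estimate. Let $\mu$ be any probability measure on $\G$,
and let $F\subseteq\G$ be a finite set containing $e$. Let $s_1,s_2,\dots$ be
independent random elements with law $\mu$, and put $w_n=s_1\cdots s_n$. Consider
the random finite set
\[
\Sigma_n=w_n^{-1}\,Fs_1\,Fs_2\cdots Fs_n .
\]
It contains $e$ and has at most $|F|^n$ elements. Hence
$1\le\|\varphi\|_{\Sigma_n}\le|F|^{n/2}$ for every $\varphi\in\cP(\G)$. We define
\[
\beta_n(\varphi)=\frac1n\big(1+\bE\log\|\varphi\|_{\Sigma_n}\big),
\qquad
\varphi_n=\frac1n\sum_{k=0}^{n-1}\mu^{*k}*\varphi .
\]
The number $\beta_n(\varphi)$ depends on $\mu$ and $F$, which will be clear from
the context.

\begin{prop}\label{prop:main}
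Let $a\in\bC\G$ be self-adjoint, with $\supp a\subseteq F$ and $\|a\|_1\le1$.
Then, for all $\varphi\in\cP(\G)$, $g\in\G$ and $n\ge1$,
\[
\mu(g)\,\big|(g\varphi_n-\mu*\varphi_n)(a)\big|\le3\sqrt{\beta_n(\varphi)} .
\]
\end{prop}

\begin{proof}
Put $c_t=1_{\{s_t=g\}}-\mu(g)$. This is a real function of $s_t$ with
$|c_t|\le1$ and $\bE c_t=0$. For $z\in\bC$, define random elements of $\bC\G$ by
$Q_0(z)=1$ and
\[
Q_t(z)=(1+zc_1a)s_1\,(1+zc_2a)s_2\cdots(1+zc_ta)s_t .
\]
We study the random entire function
\[
G(z)=e^{nz^2/2}\,\varphi\big(w_n^{-1}Q_n(z)\big).
\]
Since $Q_n(0)=w_n$, we have $G(0)=1$.

\emph{The derivative at $0$.} We have
\[
G'(0)=\sum_{t=1}^nc_t\,\varphi\big((s_t\cdots s_n)^{-1}a\,s_t\cdots s_n\big)
=\sum_{t=1}^nc_t\,(s_t\cdots s_n\varphi)(a),
\]
which is real. Put $\psi=\mu^{*(n-t)}*\varphi$. As $s_t$ is independent of
$s_{t+1},\dots,s_n$, the expectation of the $t$-th term is
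\[
\sum_{s\in\G}\mu(s)\big(1_{\{s=g\}}-\mu(g)\big)(s\psi)(a)
=\mu(g)\,(g\psi-\mu*\psi)(a).
\]
Summing over $t$ gives
\begin{equation}\label{eq:derivative}
\bE\,G'(0)=n\,\mu(g)\,(g\varphi_n-\mu*\varphi_n)(a).
\end{equation}

\emph{The imaginary axis.} Each $c_ta$ is a self-adjoint contraction in
$C^*(\G)$. So for real $y$, the element $1+iyc_ta$ has norm at most
$(1+y^2)^{1/2}\le e^{y^2/2}$ in $C^*(\G)$. Group elements are unitaries and
$\varphi$ is a state, so $|G(iy)|\le1$.

\emph{The circle $|z|=r$.} Right multiplication by $s_t$ preserves the
$\ell^2$-norm. Dropping $z$ from the notation, we obtain
\[
\|Q_t\|_2^2=\|Q_{t-1}\|_2^2+2c_t\re\langle zQ_{t-1}a,Q_{t-1}\rangle
+r^2c_t^2\|Q_{t-1}a\|_2^2 .
\]
The middle term has expectation zero, because $c_t$ has mean zero and is
independent of $Q_{t-1}$. Moreover,
$\|Q_{t-1}a\|_2\le\|Q_{t-1}\|_2\|a\|_1\le\|Q_{t-1}\|_2$. By induction,
\[
\bE\|Q_n(z)\|_2^2\le(1+r^2)^n\le e^{nr^2}.
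\]
The element $w_n^{-1}Q_n(z)$ is supported in $\Sigma_n$ and has the same
$\ell^2$-norm as $Q_n(z)$. Hence \eqref{eq:CS} gives
\[
\log^+|G(z)|\le\frac{nr^2}2+\log\|\varphi\|_{\Sigma_n}
+\frac12\log\big(1+\|Q_n(z)\|_2^2\big).
\]
By Jensen's inequality, the expectation of the last term is at most
$\frac12\log(1+e^{nr^2})\le1+nr^2/2$. Therefore
\begin{equation}\label{eq:circle}
\bE\log^+|G(z)|\le n\big(\beta_n(\varphi)+r^2\big)\qquad(|z|=r).
\end{equation}

Now apply Lemma~\ref{lem:carleman} to each realization of $G$, and take
expectations. By \eqref{eq:derivative} and \eqref{eq:circle},
\[
\mu(g)\,(g\varphi_n-\mu*\varphi_n)(a)
\le\frac4{\pi r}\big(\beta_n(\varphi)+r^2\big).
\]
For $r=\sqrt{\beta_n(\varphi)}$, the right-hand side is
$\frac8\pi\sqrt{\beta_n(\varphi)}\le3\sqrt{\beta_n(\varphi)}$. Replacing $a$ by
$-a$ completes the proof.
\end{proof}

Tensor powers allow us to pass from averages of states to measures on states.
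For $\varphi\in\cP(\G)$, define a probability measure on the orbit of $\varphi$
by
\[
\eta_n^\varphi=\frac1n\sum_{k=0}^{n-1}\sum_{s\in\G}\mu^{*k}(s)\,\delta_{s\varphi}.
\]

\begin{lemma}\label{lem:moments}
Suppose that $F$ is symmetric. Let $x_1,\dots,x_m\in F$, and let $f$ be the
monomial $\psi\mapsto\psi(x_1)\cdots\psi(x_m)$. Then, for all
$\varphi\in\cP(\G)$, $g\in\supp\mu$ and $n\ge1$,
\[
\big|(g\eta_n^\varphi)(f)-\eta_n^\varphi(f)\big|
\le\frac{6}{\mu(g)}\sqrt{m\beta_n(\varphi)}+\frac2n .
\]
\end{lemma}

\begin{proof}
Embed $\G$ diagonally in the direct power $\G^{\times m}$, and view $\mu$ as a
measure on this larger group. Put $x=(x_1,\dots,x_m)$ and
$\Phi=\varphi^{\otimes m}\in\cP(\G^{\times m})$. Since $f(s\varphi)=(s\Phi)(x)$
for $s\in\G$, we have
\[
\eta_n^\varphi(f)=\Phi_n(x),\qquad(g\eta_n^\varphi)(f)=(g\Phi_n)(x).
\]
The random set associated with the finite set $F^{\times m}$ is
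$\Sigma_n^{\times m}$, and
$\|\Phi\|_{\Sigma_n^{\times m}}=\|\varphi\|_{\Sigma_n}^m$. Thus
$\beta_n(\Phi)\le m\beta_n(\varphi)$. Applying Proposition~\ref{prop:main} in
$\G^{\times m}$ to $(x+x^{-1})/2$ and to $(x-x^{-1})/2i$, we get
\[
\mu(g)\,\big|(g\Phi_n-\mu*\Phi_n)(x)\big|\le6\sqrt{m\beta_n(\varphi)} .
\]
Finally, $\mu*\Phi_n-\Phi_n=\frac1n(\mu^{*n}*\Phi-\Phi)$ is bounded by $2/n$ at
$x$.
\end{proof}

We can now prove the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(i) Let $Y\subseteq\Sub(\G)$ be the closure of the conjugacy class of $H$. Choose
finite symmetric sets $e\in S_1\subseteq S_2\subseteq\cdots$ whose union is $\G$.

Fix $j$. Take $F=S_j$ and $\varphi=1_H$, and let $\mu$ be the uniform measure on
$S_j$. Then $\Sigma_n\subseteq S_j^{3n}$ almost surely, so
\[
\beta_n(1_H)\le\frac1n\Big(1+\frac12\log|H\cap S_j^{3n}|\Big).
\]
By the growth hypothesis applied to the set $S_j^3$, there is $n\ge j$ with
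$|S_j|\sqrt{\beta_n(1_H)}\le1/j$. Let $\nu_j$ be the measure $\eta_n^{1_H}$ for
this choice of $\mu$ and $n$. It is a probability measure on $Y$.

Let $g\in\G$, and let $f$ be the monomial defined by $x_1,\dots,x_m$. As soon as
$S_j$ contains $g,x_1,\dots,x_m$, Lemma~\ref{lem:moments} gives
\[
|(g\nu_j)(f)-\nu_j(f)|\le\frac{6\sqrt m+2}{j}.
\]
Hence every weak$^*$ cluster point $\nu$ of $(\nu_j)$ is an IRS carried by $Y$.

Next, $H$ is amenable. Indeed, if $E\subseteq H$ is a finite symmetric set
containing $e$, then $E^n=H\cap E^n$. The limit of $\frac1n\log|E^n|$ exists by
subadditivity, and it is zero by hypothesis. So every finitely generated subgroup
of $H$ has subexponential growth and is amenable. It follows that $Y$ consists of
amenable subgroups. By Theorem~\ref{thm:BDL}, $\nu$-almost every member of $Y$
is contained in $\Rad(\G)$.

(ii) Let $H\in\cA_\G$ have subexponential growth in $\G$. The closure of its
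conjugacy class is $\cA_\G$, so by (i) some $K\in\cA_\G$ is contained in
$\Rad(\G)$. Every member of $\cA_\G$ contains $\Rad(\G)$, and hence $K=\Rad(\G)$.
This is a fixed point of the minimal system $\cA_\G$, so $\cA_\G=\{\Rad(\G)\}$.
In other words, $\G/\Rad(\G)$ acts freely on $\partial_F\G$. This space is a
boundary for $\G/\Rad(\G)$, which is therefore $C^*$-simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Stabilizers of points of $\partial_F\G$ are amenable, so they have
subexponential growth in $\G$ by Lemma~\ref{lem:decay}. Now apply
Theorem~\ref{thm:B}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We first check that $\beta_n(\varphi)\to0$ whenever $\varphi$ is subexponential
and $F$ is a finite set containing $e$. Put $\ell=\sum_s\mu(s)|s|$ and
$c=\max_{x\in F}|x|$. The set $\Sigma_n$ lies in the ball of radius
$cn+2\sum_{t\le n}|s_t|$. Given $\varepsilon>0$, there is a constant $C$ such
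that $\log\|\varphi\|_{B_R}\le\varepsilon R+C$ for all $R\ge0$. Hence
\[
\beta_n(\varphi)\le\frac{1+C}{n}+\varepsilon(c+2\ell).
\]
Since $\varepsilon$ is arbitrary, $\beta_n(\varphi)\to0$.

(i) If $\varphi$ is stationary, then $\varphi_n=\mu*\varphi_n=\varphi$. Letting
$n\to\infty$ in Proposition~\ref{prop:main}, we get $(g\varphi)(a)=\varphi(a)$
for all $g\in\supp\mu$ and all self-adjoint $a\in\bC\G$. As $\supp\mu$ generates
$\G$, the state $\varphi$ is a trace.

(ii) Let $\eta$ be a stationary measure concentrated on subexponential states.
Stationarity gives $\eta=\int\eta_n^\varphi\,d\eta(\varphi)$ for every $n$. So for
$g\in\supp\mu$ and any monomial $f$,
\[
|(g\eta)(f)-\eta(f)|
\le\int\big|(g\eta_n^\varphi)(f)-\eta_n^\varphi(f)\big|\,d\eta(\varphi).
\]
The integrand is at most $2$, and by Lemma~\ref{lem:moments} it tends to zero for
$\eta$-almost every $\varphi$. By dominated convergence, $g\eta=\eta$. Thus $\eta$
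is $\G$-invariant. The statement on subgroups follows from
$\|1_H\|_{B_R}^2=|H\cap B_R|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
(i) The first assertion follows from Lemma~\ref{lem:decay} and
Theorem~\ref{thm:C}(i). For the second, let $A_n$ be the operator inside the
norm, and suppose that $\|A_n\|\ge2c>0$ for infinitely many $n$. For each such
$n$, choose a state $\psi$ on $C_r^*(\G)$ with $|\psi(A_n)|\ge c$, and put
\[
\chi_n=\frac1n\sum_{k=0}^{n-1}\mu^{*k}*\psi .
\]
Then $|\chi_n(g)|=|\psi(A_n)|\ge c$ and $\|\mu*\chi_n-\chi_n\|\le2/n$. A cluster
point $\chi$ of these states is a $\mu$-stationary state on $C_r^*(\G)$ with
$|\chi(g)|\ge c$. By the first assertion it is a trace, which is impossible since
$g\notin\Rad(\G)$.

(ii) Let $\eta$ be a $\mu$-stationary random subgroup. By Lemma~\ref{lem:rad}, its
image under $H\mapsto\Rad(H)$ is a $\mu$-stationary random subgroup concentrated
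on amenable subgroups. By Lemma~\ref{lem:decay} and Theorem~\ref{thm:C}(ii), this
image is an IRS. Theorem~\ref{thm:BDL} now shows that $\Rad(H)$ is trivial for
$\eta$-almost every $H$. Each such $H$ has subexponential decay, so it is
$C^*$-simple by Theorem~\ref{thm:A}.
\end{proof}

We finish with the corresponding criterion for crossed products. It uses a
theorem of Kawabe \cite[Theorem~6.1]{Kawabe}: for a minimal compact $\G$-space
$X$, the algebra $C(X)\rtimes_r\G$ is simple if and only if no amenable subgroup
of a point stabilizer is confined in $\G$.

\begin{cor}\label{cor:crossed}
Suppose that every amenable subgroup of $\G$ has subexponential growth in $\G$,
as is the case if $\G$ has rapid decay. Let $X$ be a minimal compact metrizable
$\G$-space. Then $C(X)\rtimes_r\G$ is simple if and only if $\Rad(\G)$ acts
topologically freely on $X$.
\end{cor}

\begin{proof}
Write $N=\Rad(\G)$, and suppose first that $N$ acts topologically freely. By the
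Baire category theorem, there is $z\in X$ with $N\cap\G_z=\{e\}$. Let
$H\le\G_x$ be amenable. By Theorem~\ref{thm:B}(i), there are $g_i\in\G$ with
$g_iHg_i^{-1}\to K\le N$. Passing to a subsequence, we may assume that
$g_ix\to y$, and then $K\le N\cap\G_y$. By minimality and compactness, there are
$h_j\in\G$ such that $h_jy\to z$ and $h_jKh_j^{-1}$ converges. The limit lies in
$N\cap\G_z=\{e\}$. Hence $H$ is not confined, and the crossed product is simple.

Conversely, suppose that some $h\in N\setminus\{e\}$ fixes a non-empty open set
$U$ pointwise. By minimality, $X=g_1U\cup\dots\cup g_mU$ for some
$g_1,\dots,g_m\in\G$. For every $y\in X$, the group $N\cap\G_y$ then contains one
of the elements $g_ihg_i^{-1}$. Every conjugate of $N\cap\G_x$ has this form, so
the amenable subgroup $N\cap\G_x$ is confined. Hence the crossed product is not
simple.
\end{proof}

\end{document}
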